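\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\newcommand{\SO}{\mathcal O}
\newcommand{\SQ}{\mathcal Q}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\pa}[1]{\par\medskip\noindent(#1)\ }
\newcommand{\sect}[1]{\par\bigskip\noindent{\bf #1}\par\nobreak}
\newcommand{\Prf}{\par\smallskip\noindent{\it Proof. }}

\title[Adjoint linear systems on polarized threefolds]
{Fujita's very ampleness conjecture for threefolds\\ holds off a finite set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
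\maketitle

\sect{\S0. Introduction}

This paper concerns the three-dimensional case of the following conjecture of
Fujita (Conjecture B in [{\bf F2}]). We work over $\BC$.

\pa{0.1} {\bf Conjecture.} {\sl On a smooth projective $n$-fold $M$ with
canonical bundle $K$ and ample line bundle $L$, the bundle $K+tL$ is very ample
if $t\ge n+2$, and also if $t=n+1$ and $L^n>1$.}

\smallskip
For surfaces this follows from Reider's theorem [{\bf R}]. We recall what is
known for threefolds.

\pa{0.2} {\it Fact.} {\sl If $n=3$, then $K+4L$ is spanned, and so is $K+3L$
when $L^3>1$.}

\smallskip
See [{\bf EL1}] and [{\bf F1}]. The recent preprint [{\bf O}] proves that
$K+(n+1)L$ is spanned in every dimension. We do not use these results.

\pa{0.3} {\it Fact.} {\sl If $n=3$, the morphism given by $|K+tL|$ is injective
for $t\ge6$ and birational for $t=5$.}

\smallskip
The first assertion is the main theorem of [{\bf F2}], and the second is
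[{\bf GL}; Corollary 5.3]. Separation theorems for distinct points in every
dimension are proved in [{\bf AS}] and [{\bf Ha}]. Their bounds exceed $6$ when
$n=3$.

\pa{0.4} Less is known about tangent vectors, which are not treated in
[{\bf F2}]. A weak estimate is given in [{\bf Le}], and Siu [{\bf Si}] has
announced a very ampleness theorem with a bound weaker than the conjectured one.
In [{\bf BBMT}] the very ampleness of $K+6L$ on a threefold is deduced from a
conjectural inequality of Bogomolov--Gieseker type, but that inequality fails on
some threefolds [{\bf Sc}].

We prove both clauses of (0.1) for threefolds, with the conjectured bounds,
except for tangent vectors at finitely many points.

\pa{0.5} {\bf Theorem.} {\sl Let $(M,L)$ be a smooth polarized threefold.
Suppose that $t\ge5$, or that $t=4$ and $L^3>1$. Then:

\noindent{\rm1)} $K+tL$ is spanned, and the morphism $\rho$ which it defines is
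injective.

\noindent{\rm2)} The set $X$ of points at which $\rho$ is not an immersion is
finite. Every point of $X$ lies on a curve $C$ such that $\mult_CS>L^2S$ for
some surface $S\subset M$.

\noindent{\rm3)} If $t\ge5$ and $x\in X$, then $d\rho$ has rank two at $x$, and
there is a curve $C'$ with $\mult_xC'>(t-3)LC'$.}

\pa{0.6} {\bf Corollary.} {\sl On a smooth polarized threefold, $|K+5L|$
separates all but finitely many subschemes of length two. If $jL$ is spanned for
some $j\ge2$, then $K+tL$ is very ample for $t\ge j+3$. In particular $K+5L$ is
very ample if $2L$ is spanned.}

\pa{0.7} {\it Example.} On $(\BP^3,\SO(1))$ the bundle $K+4L$ is trivial. On a
$\BP^2$-bundle over a curve with $L=\SO(1)$ on the fibers, $K+3L$ is trivial on
the fibers, however large $L^3$ is. So the range of $t$ in 1) and 2) is optimal.

\pa{0.8} Conjecture (0.1) predicts that $X$ is empty. We do not prove this; the
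remaining difficulty is described in (2.10).

As in [{\bf F2}], we impose a singularity at the given points, split $aL$ into a
semiample part and a fixed part, and apply the vanishing theorem to one component
of the fixed part. The main new step is the inequality (1.8), which bounds the
fixed part along surfaces and along moving curves by letting $a$ vary. It is in
the spirit of Demailly's self-intersection inequality [{\bf D}] and of the volume
estimates in [{\bf F1}] and [{\bf Ka}]. The argument on curves in (2.4) is a
version of the deficit method (see [{\bf He}]), and (1.4) adapts the
differentiation argument of [{\bf EL2}].

\sect{\S1. Preliminaries}

\pa{1.1} {\it Notation.} From now on $(M,L)$ is a smooth polarized threefold and
$d=L^3$. Curves and surfaces are reduced and irreducible. By the index theorem,
$LD^2\le(L^2D)^2/d$ for every $\BQ$-divisor $D$ on $M$.

A {\it model} is a birational morphism $f:Y\to M$ with $Y$ smooth and projective.
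We put $R=K_Y-f^*K$, and $r_F=1+\ord_FR$ for a prime divisor $F$ on $Y$.
Divisors are identified with their pull-backs to higher models; in particular we
write $L$ for $f^*L$. A model is {\it good} for a divisor $G$ if the union of
$\Supp G$ and the exceptional set is a divisor with simple normal crossings. For
a nonzero ideal $\fa\subset\SO_M$ we define $\dv\fa$ by
$\fa\SO_Y=\SO_Y(-\dv\fa)$ on a sufficiently high model. If $\fa$ has finite
colength, then $(\dv\fa)^3$ is the sum of its Samuel multiplicities.

\pa{1.2} For an effective divisor $G$ with rational or real coefficients, set
\[ J(G)=f_*\SO_Y(R-\lfloor G\rfloor) \]
on a good model. This ideal does not depend on the good model. If $G$ is a
$\BQ$-divisor and $aL-G$ is nef for some $a<t$, the Kawamata--Viehweg vanishing
theorem and its relative form give
\[ R^1f_*\SO_Y(R-\lfloor G\rfloor)=0,\qquad H^1(M,J(G)\otimes(K+tL))=0. \]
See [{\bf La}; Chapter 9].

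We have $J(j\dv\fm_x)=\fm_x^{j-2}$ for integers $j\ge3$. For a nonzero tangent
vector $\xi$ at $x$, let $\fa_\xi$ be the ideal of the corresponding scheme of
length two. In suitable coordinates $\xi=\partial/\partial z_3$ and
$\fa_\xi=(z_1,z_2,z_3^2)$, so $(\dv\fa_\xi)^3=2$. The monomial valuation with
weights $(2,2,1)$ has $r_F=5$ and takes the value $2$ on $\fa_\xi$. Hence
\[ J(\tfrac52\dv\fa_\xi)\subset\fm_x,\qquad J(3\dv\fa_\xi)\subset\fa_\xi. \]

\pa{1.3} For a curve $C\subset M$ and an effective $\BQ$-divisor $G$ on a model,
put
\[ \alpha_C(G)=\sup_F\ \ord_F(G)/r_F, \]
where $F$ runs over the prime divisors on all models whose image contains $C$.
This is the reciprocal of the log canonical threshold at the generic point of
$C$, and it can be computed on any good model. It is monotone, homogeneous and
subadditive in $G$. For an effective $\BQ$-divisor $D$ on $M$ we have
$\alpha_C(D)\le\mult_CD$. We need the codimension two case of
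[{\bf dFEM}; Theorem 1.2].

\smallskip\noindent
{\bf Theorem.} {\sl If $C$ is an irreducible component of the zero set of an
ideal $\fb$, then the Samuel multiplicity of $\fb\SO_{M,C}$ satisfies
$e_C(\fb)\ge4\,\alpha_C(\dv\fb)^2$.}

\pa{1.4} Call a curve $C$ {\it special} if $\mult_CS>L^2S$ for some surface $S$,
and {\it ordinary} otherwise.

\smallskip\noindent
{\bf Lemma.} {\sl There are at most countably many special curves.}

\Prf For each $s\ge1$, the pairs $(S,C)$ with $L^2S=s$ and $\mult_CS\ge s+1$ are
parametrized by countably many varieties. So, if the lemma fails, there is a
family $(S_\tau,C_\tau)$ of such pairs over a smooth curve $T$ with $C_\tau$ not
constant. Since $C_\tau$ lies in the singular locus of $S_\tau$, the surface
$S_\tau$ is not constant either.

Near a general point of the total space of the $C_\tau$ in $M\times T$, choose
coordinates $(w_1,w_2,w_3,\tau)$ in which this total space is $w_1=w_2=0$. The
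local equation $h$ of the family $S_\tau$ lies in $(w_1,w_2)^{s+1}$, so each of
its first derivatives lies in $(w_1,w_2)^s$. Fix a general $\tau$ and write
$(S,C)=(S_\tau,C_\tau)$. Differentiating the local equations along the factor $T$
gives a section of $\SO_S(S)$, which is nonzero because $S_\tau$ moves. Its zero
cycle represents $S^2$ and contains $C$ with multiplicity at least $s(s+1)$.
Thus $s(s+1)\le LS^2\le s^2/d$, a contradiction. \qed

\pa{1.5} For the rest of this section, fix an ideal $\fa$ whose zero set
$\Sigma$ is finite and nonempty, and a positive rational multiple $E$ of
$\dv\fa$. Put
\[ e=E^3,\qquad a_0=\inf\{a\mid aL-E\text{ is big}\}. \]
For $a\in\BQ$, an {\it $a$-divisor} is a $\BQ$-divisor $G\ge E$ on some model
such that $aL-G$ is semiample. Such divisors exist for all rational $a>a_0$, and
$E$ is one for $a\gg0$. They have the following properties.

\noindent a) An $a$-divisor is an $a'$-divisor for every rational $a'\ge a$.

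\noindent b) If $G_i$ is a $b_i$-divisor for $i=0,1$, and $\theta\in[0,1]$ is
rational, then $(1-\theta)G_0+\theta G_1$ is a
$((1-\theta)b_0+\theta b_1)$-divisor.

\noindent c) For any two $a$-divisors $G_0,G_1$ there is an $a$-divisor $G$ with
$G\le G_0$ and $G\le G_1$.

\noindent For c), take $j$ sufficiently divisible and let $jG$ be the divisor of
the ideal $\SO_Y(-jG_0)+\SO_Y(-jG_1)$ on a higher model.

Put $\delta(G)=L^2G=L^2f_*G$. For rational $a>a_0$, let $\delta(a)$ and
$\alpha_C(a)$ be the infima of $\delta(G)$ and $\alpha_C(G)$ over all
$a$-divisors $G$. These functions of $a$ are nonincreasing and convex by a) and
b), and they vanish for $a\gg0$. We extend them continuously to all real $a>a_0$.

\pa{1.6} {\bf Lemma.} {\sl Let $G$ be an $a$-divisor, $D=f_*G$, and $C$ a curve.
Then $G'=G-f^*D$ is effective. With $\delta=\delta(G)$ and $\beta=\alpha_C(G')$
we have $\delta\le ad$, $\alpha_C(G)\le\mult_CD+\beta$, and}
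\[ a^2d-(aL-G)^2L\ \ge\ 2a\delta-\delta^2/d+4\beta^2. \]

\Prf For sufficiently divisible $j$, the divisor $jG$ is the divisor of the base
ideal of a subsystem of $|jaL|$. This ideal is $\SO_M(-jD)\,\fb$, where the zero
set of $\fb$ has dimension at most one. So $jG'=\dv\fb\ge0$. The first inequality
follows from $(aL-G)L^2\ge0$, and the second from (1.3).

Since $G'$ is exceptional, the projection formula gives
\[ (aL-G)^2L=(aL-D)^2L+G'^2L. \]
The first term is at most $(ad-\delta)^2/d$ by the index theorem. For the second,
$-f_*((\dv\fb)^2)$ is the one-dimensional part of the Segre class of $\fb$. It
equals $\sum e_{\Gamma}(\fb)[\Gamma]$, summed over the curves $\Gamma$ in the zero
set of $\fb$ [{\bf Fu}; \S4.3]. Hence $-G'^2L\ge4\beta^2$ by (1.3). (If $C$ is not
in the zero set, then $\beta=0$.) \qed

\pa{1.7} We use the differentiability of the volume [{\bf BFJ}; Theorem A] in the
following form.

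\smallskip\noindent
{\bf Theorem.} {\sl For $a>a_0$ the function $\vol(aL-E)$ is continuously
differentiable. Its derivative is $3\sup\,(aL-E-N)^2L$, where $N$ runs over the
effective $\BQ$-divisors on models such that $aL-E-N$ is nef.}

\smallskip
By Kodaira's lemma the supremum is unchanged if we require $aL-E-N$ to be ample.
Define
\[ q(a)=a^2d-\tfrac13\tfrac{\partial}{\partial a}\vol(aL-E)\quad(a>a_0),
   \qquad q(a)=a^2d\quad(0\le a\le a_0). \]
For rational $a>a_0$, then, $q(a)$ is the infimum of $a^2d-(aL-G)^2L$ over the
$a$-divisors $G$. In particular $q\ge0$ by (1.6). The volume is continuous, is zero
for $a\le a_0$, and equals $a^3d-e$ for $a\gg0$. Therefore
\[ e=3\int_0^\infty q(a)\,da=a_0^3d+3\int_{a_0}^\infty q(a)\,da. \tag{1.7.1} \]

\pa{1.8} {\bf Proposition.} {\sl Let $(\varphi,u)$ be either $(\delta,0)$, or
$(\alpha_C,\frac14)$ for an ordinary curve $C$. If $b>a_0$ and
$\varphi(b)\ge m>0$, then for some $\sigma>0$}
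\[ e\ \ge\ \frac{(m+\sigma b)^3}{\sigma(\sigma+u)(1+\sigma/d)}. \]

\Prf Define a continuous nondecreasing function $\psi_u$ by
\[ \psi_u(x)=\begin{cases}
 0 & x\le0,\\
 x^2/u & 0<x\le u,\\
 d-(d-x)^2/(d-u) & u<x\le d,\\
 d & x>d.\end{cases} \]
For $0\le y\le d$ and $z\ge0$ we have
\[ \psi_0(y)=2y-y^2/d,\qquad \psi_{1/4}(y+z)\le2y-y^2/d+4z^2. \]
To check the inequality, fix $x=y+z$. The right side is then convex in $y$. Its
minimum is at $y=0$ if $x\le\frac14$, at $y=d(x-\frac14)/(d-\frac14)$ if
$\frac14\le x\le d$, and at $y=d$ if $x\ge d$. The minimum value is $\psi_{1/4}(x)$
in the first two cases, and is at least $d$ in the third.

If $C$ is ordinary, then $\mult_CD\le\delta(G)$ in (1.6). So, for both choices of
$(\varphi,u)$, (1.6) gives $q(a)\ge a^2\psi_u(\varphi(a)/a)$ for rational $a>a_0$.
By continuity this holds for all $a>a_0$.

The convex function $\varphi$ is positive at $b$ and zero for $a\gg0$, so a
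supporting line at $b$ has slope $-\sigma<0$. With $w=m+\sigma b$ we get
$\varphi(a)\ge w-\sigma a$, and hence
\[ q(a)\ge a^2\psi_u(w/a-\sigma). \]
This also holds for $0<a\le a_0$, since $\psi_u\le d$. Substitute $x=w/a-\sigma$
in (1.7.1) and integrate by parts:
\[ e\ge3w^3\int_0^\infty\frac{\psi_u(x)\,dx}{(x+\sigma)^4}
   =w^3\int_0^d\frac{\psi_u'(x)\,dx}{(x+\sigma)^3}
   =\frac{w^3d}{\sigma(\sigma+u)(\sigma+d)}. \]
This is the asserted inequality. \qed

\pa{1.9} {\bf Corollary.} {\sl Let $C$ be any ordinary curve.

\noindent{\rm1)} If $e\le64$, then $a_0\le4$, $\delta(5)<1$ and $\alpha_C(5)<1$.
If moreover $a_0<4$, then $\delta(4)<\frac43$.

\noindent{\rm2)} If $d\ge2$ and $e\le\frac{125}2$, then $a_0<\frac{10}3$,
$\delta(\frac{10}3)<\frac53$ and $\delta(4)<1$.

\noindent{\rm3)} If $d\ge2$ and $e\le54$, then $\alpha_C(4)<1$.}

\Prf The bounds for $a_0$ follow from $a_0^3d\le e$. For the rest, we check that
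the right side of (1.8) exceeds the given bound for $e$, for every $\sigma>0$.

1) Let $(b,m)=(5,1)$. We have $1+5\sigma>4(\sigma+u)$ and
$(1+5\sigma)^2-16\sigma(1+\sigma)=(3\sigma-1)^2\ge0$, so the right side exceeds
$64$. For $(b,m,u)=(4,\frac43,0)$ it is at least
$64(\sigma+\frac13)^3/(\sigma^3+\sigma^2)>64$.

2) Write $m+\sigma b=m(1+\frac\sigma2)+2\cdot\frac\sigma2(b-\frac m2)$. By the
inequality of arithmetic and geometric means, the right side for $u=0$ is at
least $\frac{27}4m(b-\frac m2)^2$. This is $\frac{1125}{16}$ for
$(b,m)=(\frac{10}3,\frac53)$ and $\frac{1323}{16}$ for $(b,m)=(4,1)$. Both exceed
$70$.

3) For $(b,m,u)=(4,1,\frac14)$ the right side is at least
$8(1+4\sigma)^2/(\sigma(\sigma+2))$. This is at least $56$, because
$(1+4\sigma)^2-7\sigma(\sigma+2)=(3\sigma-1)^2$. \qed

\sect{\S2. Main Result}

\pa{2.1} In this section $t$ is as in (0.5), and $A$ is the sheaf $\SO_M(K+tL)$.
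Let $\Sigma$ and $E$ be as in (1.5). We consider $\BC$-linear forms on the sum of
stalks $\bigoplus_{x\in\Sigma}A_x$. Such a form {\it kills} a subsheaf if it
vanishes on the stalks of that subsheaf at all points of $\Sigma$. An
{\it obstruction} for $E$ is a nonzero vector space $\Lambda$ of forms which kill
$J(E)A$ and vanish on the image of $H^0(M,A)$.

In (2.2)--(2.5) we assume that an obstruction $\Lambda$ is given. In
(2.6)--(2.8) we choose $E$ and $\Lambda$ to suit each assertion of (0.5).

\pa{2.2} For a divisor $G\ge E$ with real coefficients, let $c(G)$ be the least
$c>0$ such that some nonzero element of $\Lambda$ kills $J(cG)A$. It exists and
is at most $1$, since $\lfloor cG\rfloor$ is a right continuous step function of
$c$ and $J(G)\subset J(E)$.

On divisors supported in a fixed simple normal crossing divisor, $c(G)$ is
continuous. Indeed, let $0<c_1<c(G)<c_2$. For $G'$ near $G$ we have
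$\lfloor c_1G'\rfloor\le\lfloor c_1G\rfloor$ and $c_2G'\ge c(G)G$, so
$c_1<c(G')\le c_2$.

An $a$-divisor $G$ on a good model will be called {\it general} if $a<t$, if
$aL-G$ is ample, and if for each $c\in(0,1]$ at most one coefficient of $cG$ is a
positive integer.

Every $a$-divisor $G$ with $a<t$ is a limit, on any good model, of general
$a'$-divisors with $a'\to a$. To see this, take an effective exceptional
$\BQ$-divisor $\Theta$ with $L-\Theta$ ample. Replace $(a,G)$ by
$(a+\epsilon,G+\epsilon\Theta)$, and then increase the nonzero coefficients by
small general rational numbers.

\pa{2.3} Let $G$ be a general $a$-divisor on $f:Y\to M$, and put $c=c(G)$. By the
minimality of $c$, some prime divisor $F$ has a positive integer coefficient in
$cG$, and $F$ is unique. We call $f(F)$ the {\it center} of $G$. Put
\[ J=J(cG),\qquad J'=f_*\SO_Y(R-\lfloor cG\rfloor+F),\qquad Q=J'A/JA. \]
Then $J'=J((c-\epsilon)G)$ for small $\epsilon>0$, so no nonzero element of
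$\Lambda$ kills $J'A$. Let $\Lambda_0\ne0$ be the subspace of $\Lambda$ killing
$JA$. Each nonzero element of $\Lambda_0$ induces a nonzero form on
$\bigoplus_{x\in\Sigma}Q_x$. This form vanishes on $H^0(M,Q)$, because
$H^1(M,JA)=0$ by (1.2). Since $Q$ is supported on $f(F)$, it follows that
{\it the center is not a point.}

A germ $h\in J'\setminus J$ satisfies $\ord_Fh+r_F=c\ord_FG$. Therefore
\[ c\ord_FG\ge r_F. \tag{2.3.1} \]
In particular, {\it if the center is a surface, then $c\,\delta(G)\ge1$.}

We also obtain the following statement.

\pa{2.3.2} {\sl If $G$ is any $a$-divisor with $a<t$ and $\delta(G)<1$, then there
is a general $a'$-divisor whose center is a curve $C$ with $\alpha_C(G)\ge1$.}

\smallskip
Indeed, take a general $G'$ close to $G$. Since $\delta(G')<1$, its center is a
curve. A strict inequality $\ord_FG<r_F$ persists for $G'$, so by (2.3.1) the
divisor $F$ attached to $G'$ satisfies $\ord_FG\ge r_F$.

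\pa{2.4} Let $G$ be general, and suppose that its center is a curve $C$. Let
$\nu:\tilde C\to C$ be the normalization and $g:F\to\tilde C$ the induced map.
Put $H=(tL-cG)|_F$. By adjunction and the relative vanishing in (1.2),
\[ Q=\nu_*\SQ,\qquad\text{where }\SQ=g_*\SO_F(K_F+\lceil H\rceil). \]
The sheaf $\SQ$ is nonzero and locally free on $\tilde C$. Hence, for $x\in C$,
\[ \dim Q/\fm_xQ=\rank\SQ\cdot\mult_xC. \tag{2.4.1} \]
In particular $C$ is smooth at $x$ if $J'_x=\SO_x$.

For an effective $\BQ$-divisor $\Delta$ on $\tilde C$ supported over $\Sigma$, put
\[ \SQ_\Delta=g_*\SO_F(K_F+\lceil H-g^*\Delta\rceil)\subset\SQ. \]
This subsheaf has finite colength, and its stalk at a point depends only on the
coefficient of $\Delta$ there. For effective integral $\Delta'$ we have
$\SQ_{\Delta+\Delta'}=\SQ_\Delta(-\Delta')$. We call $\Delta$ {\it sufficient} if
some nonzero element of $\Lambda_0$ kills $\nu_*\SQ_\Delta$.

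Since $\Supp E=f^{-1}(\Sigma)$, the divisor $F$ is not a component of $E$. We have
$E|_F=g^*E_C$, where $E_C$ is the corresponding multiple of the divisor of
$\fa\SO_{\tilde C}$.

\smallskip\noindent
{\bf Lemma.} {\sl {\rm1)} Every sufficient divisor has degree greater than
$(t-ac)LC$.

\noindent{\rm2)} Every element of $\Lambda_0$ kills $\nu_*\SQ_{(1-c)E_C}$.}

\Prf 1) Suppose $\deg\Delta\le(t-ac)LC$. Then
\[ H-g^*\Delta=c\,(aL-G)|_F+g^*\bigl((t-ac)\nu^*L-\Delta\bigr) \]
is ample. Its fractional part has simple normal crossing support, because
$f^{-1}(\Sigma)\subset\Supp G$. The vanishing theorem on $F$ and the Leray
sequence give $H^1(\tilde C,\SQ_\Delta)=0$. So $H^0(\SQ)$ maps onto
$\SQ/\SQ_\Delta$. An element of $\Lambda_0$ which kills $\nu_*\SQ_\Delta$
therefore kills $Q$, and is zero by (2.3).

2) Put $G^\sharp=cG+(1-c)E$ and
$J^\sharp=f_*\SO_Y(R-\lfloor G^\sharp\rfloor+F)\subset J'$. The divisor
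$-G^\sharp$ is $f$-nef, so $R^1f_*\SO_Y(R-\lfloor G^\sharp\rfloor)=0$. Hence the
image of $J^\sharp A$ in $Q$ is $\nu_*\SQ_{(1-c)E_C}$. Now $G\ge E$, while $F$
has coefficient at least $1$ in $cG$ and coefficient $0$ in $E$. Thus
$G^\sharp-F\ge E$, so $J^\sharp\subset J(E)$, and $\Lambda$ kills $J^\sharp A$.
\qed

\pa{2.5} {\it Claim.} {\sl Suppose that we are in one of the following cases,
and define $p$ and $k$ accordingly:

\noindent{\rm i)} $t\ge5$, $e\le64$, $p=t-3$, $k=4p$;

\noindent{\rm ii)} $t=4$, $d\ge2$, $e\le\frac{125}2$, $p=2$, $k=5$.

\noindent Then there is a general $a$-divisor $G$ whose center is a curve, and
such that $c=c(G)$ satisfies $t-ac>\min\{p,\,k(1-c)\}$.}

\Prf In both cases $0<p<t<k$. Put $m=k/(k-p)$ and $b=(t-p)m$. Then $b<t$ and
$(k-b)/(k-t)=m$. Explicitly, $(b,m)$ is $(4,\frac43)$ in case i) and
$(\frac{10}3,\frac53)$ in case ii).

We first show that $a_0<b$. Otherwise, by (1.9), we are in case i) with $a_0=4$.
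Then (1.7.1) forces $q(a)=0$ for all $a>4$. By (1.6) there are $\frac92$-divisors
$G$ for which $\delta$ and $\beta$ are arbitrarily small, uniformly in $C$. If
$jL$ is very ample, then $\mult_CD\le j^2L^2D$ for every curve $C$ and every
effective $D$. So we can arrange that $\delta(G)<1$ and $\alpha_C(G)<1$ for all
$C$. This contradicts (2.3.2).

Hence $\delta(b)<m$ and $\delta(t)<1$ by (1.9). By continuity we can choose
rational numbers $b_0<b$ and $b_1<t$, and $b_i$-divisors $G_i$ on a common good
model, with $\delta(G_0)<m$ and $\delta(G_1)<1$. For $0\le\theta\le1$ put
\[ G_\theta=(1-\theta)G_0+\theta G_1,\qquad b_\theta=(1-\theta)b_0+\theta b_1, \]
\[ c_\theta=c(G_\theta),\qquad m_\theta=(1-\theta)m+\theta. \]

Suppose that the claim is false. For rational $\theta$, approximate $G_\theta$ by
general divisors and apply (2.3). We find that one of the following holds:
\[ \text{(S)}\quad c_\theta\,\delta(G_\theta)\ge1;\qquad\qquad
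   \text{(C)}\quad t-b_\theta c_\theta\le\min\{p,\,k(1-c_\theta)\}. \]
Both conditions are closed, so one of them holds for every $\theta\in[0,1]$.
Condition (S) gives $1/c_\theta\le\delta(G_\theta)<m_\theta$. Condition (C) gives
\[ 1/c_\theta\ \ge\ (k-b_\theta)/(k-t)\ >\ m_\theta. \]
So the continuous function $1/c_\theta-m_\theta$ has no zero on $[0,1]$. It is
nonnegative at $\theta=1$, since $c_1\le1$. Hence it is positive at $\theta=0$,
and (C) holds there. But then $t-p\le b_0c_0<b/m=t-p$, a contradiction. \qed

\pa{2.6} {\it Distinct points.} Suppose that $H^0(M,A)\to A|_x\oplus A|_y$ is not
surjective for some $x\ne y$. Put $\Sigma=\{x,y\}$. Let $\Lambda$ be spanned by a
nonzero form $\lambda=\lambda_x+\lambda_y$ on $A|_x\oplus A|_y$ which vanishes on
the image.

If $t\ge5$, take $E=3\dv(\fm_x\fm_y)$. Then $e=54$.

If $t=4$, then $d\ge2$. For $z=x$ and $z=y$, a count of conditions gives $j>0$ and
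$D_z\in|jL|$ with $\mult_zD_z>j$. Every curve $C$ through $z$ with $LC=1$ lies in
$D_z$. Choose a tangent vector $\xi_z$ at $z$ outside the tangent cone of $D_z$,
and take $E=\frac52\dv(\fa_{\xi_x}\fa_{\xi_y})$. Then $e=\frac{125}2$.

In both cases $\Lambda$ is an obstruction for $E$ by (1.2). Let $G$ be given by
(2.5), with center $C$. Let $\Sigma'$ be the set of $z\in\Sigma$ such that
$\lambda_z$ is nonzero on $Q_z$. For $z\in\Sigma'$ we have $z\in C$ and
$J'_z=\SO_z$, so $C$ is smooth at $z$ by (2.4.1). Let $e_z$ be the coefficient of
$z$ in $E_C$. The form $\lambda_z$ vanishes on $\fm_zQ_z$, and also on the stalk of
$\SQ_{(1-c)E_C}$ by Lemma (2.4). Hence
\[ \Delta=\sum_{z\in\Sigma'}\min\{1,\,(1-c)e_z\}\,z \]
is sufficient.

If $t\ge5$, then $e_z=3$. If $t=4$, then $e_z=5$ when $C$ is tangent to $\xi_z$, and
$e_z=\frac52$ otherwise. By the choice of $\xi_z$, tangency is possible only when
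$LC\ge2$. Thus in every case
\[ \deg\Delta\le\min\{p,\,k(1-c)\}\,LC<(t-ac)LC. \]
This contradicts Lemma (2.4). So $A$ is spanned and $\rho$ is injective, which is
assertion 1) of (0.5).

\pa{2.7} {\it Finiteness of $X$.} Let $x\in X$, and fix $s_0\in H^0(M,A)$ with
$s_0(x)\ne0$. To a tangent vector $\xi$ at $x$ we attach the form
$\lambda_\xi(s)=\xi(s/s_0)$ on $A_x$. It kills $\fa_\xi A$, and it vanishes on
$H^0(M,A)$ exactly when $d\rho(\xi)=0$.

Choose $\xi\ne0$ with $d\rho(\xi)=0$. Put $\Sigma=\{x\}$ and $E=3\dv\fa_\xi$. Then
$e=54$, and $\Lambda=\BC\lambda_\xi$ is an obstruction by (1.2). By (1.9) we have
$\delta(t)<1$, and $\alpha_C(t)<1$ for every ordinary curve $C$.

Take a $b$-divisor $G_0$ with $b<t$ and $\delta(G_0)<1$. A curve $C$ with
$\alpha_C(G_0)\ge1$ is the image of a component of $G_0$ on a fixed good model, so
there are only finitely many such curves. Let $C_1,\dots,C_l$ be the ordinary ones
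among them. For a rational $a\in(b,t)$ close to $t$ we have $\alpha_{C_i}(a)<1$ for
all $i$. By (1.5) there is an $a$-divisor $G_1\le G_0$ with $\alpha_{C_i}(G_1)<1$
for all $i$. Then $\delta(G_1)<1$, and $\alpha_C(G_1)<1$ for every ordinary $C$.

By (2.3.2) there is a general $a'$-divisor $G$ whose center $C$ is a special curve.
With $c=c(G)$, Lemma (2.4) gives
\[ (1-c)\deg E_C>(t-a'c)LC\ge t(1-c). \]
Hence $\deg E_C>t\ge4$, and in particular $x\in C$. If $C$ were smooth at $x$ and
not tangent to $\xi$, we would have $\deg E_C=3$. So either $C$ is singular at $x$,
or $\rho|_C$ is not an immersion at $x$.

By (2.6) the map $\rho|_C$ is injective, so each curve $C$ has only finitely many
points of these two kinds. By (1.4) the set $X$ is therefore countable. It is also
Zariski closed, hence finite. This proves assertion 2).

\pa{2.8} {\it The points of $X$ when $t\ge5$.} Let $x\in X$. Let $W$ be a subspace of
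the kernel of $d\rho$ at $x$, of dimension one or two, and let
$\Lambda=\{\lambda_\xi\mid\xi\in W\}$. Put $\Sigma=\{x\}$ and $E=4\dv\fm_x$. Then
$e=64$ and $J(E)=\fm_x^2$, so $\Lambda$ is an obstruction.

Let $G$ be given by (2.5), with center $C$. Let $Z$ be the divisor of
$\fm_x\SO_{\tilde C}$. Then $E_C=4Z$, and $\mu=\deg Z$ is the multiplicity of $C$
at $x$. Put $\gamma=\min\{1,4(1-c)\}$. By (2.4) and (2.5),
\[ \deg\Delta>(t-3)\,\gamma\,LC\ \ge\ 2\gamma
   \qquad\text{for every sufficient }\Delta. \tag{2.8.1} \]

Suppose that $J'_x=\SO_x$. Then $\mu=1$ by (2.4.1). Both $2Z$ and $4(1-c)Z$ are
sufficient, and the smaller of them has degree at most $2\gamma$. This contradicts
(2.8.1). Thus $J'\subset\fm_x$.

Now $\nu_*\SQ(-Z)=\fm_xQ$ is the image of $\fm_xJ'A\subset\fm_x^2A$, so it is killed
by $\Lambda_0$. Together with Lemma (2.4), this shows that every element of
$\Lambda_0$ kills $\nu_*\SQ_{\gamma Z}$. By (2.8.1),
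\[ \mu>(t-3)LC\ge2. \]
So $C$ can serve as the curve $C'$ in assertion 3).

It remains to exclude $\dim W=2$. In that case $J'_x$ contains two members of a
regular system of parameters, because no nonzero element of $\Lambda$ kills $J'A$.
The quotient of $\SO_x$ by these two elements is a discrete valuation ring, so
$J'_x$ is generated by at most three elements. Since $\mu\ge3$, (2.4.1) forces
$\mu=3$ and $\rank\SQ=1$, and the surjection $J'A/\fm_xJ'A\to Q/\fm_xQ$ is
bijective. Hence $J\subset\fm_xJ'\subset\fm_x^2$, and $\Lambda_0=\Lambda$ has
dimension two.

Choose a point $P$ of $Z$ and put $\Delta=\gamma(Z-P)$. Since $\gamma\le1$,
\[ \SQ_\Delta(-P)=\SQ_{\gamma Z+(1-\gamma)P}\subset\SQ_{\gamma Z}\subset\SQ_\Delta. \]
As $\SQ$ has rank one, $\SQ_\Delta/\SQ_{\gamma Z}$ has length at most one. So some
nonzero element of $\Lambda_0$ kills $\nu_*\SQ_\Delta$. Thus $\Delta$ is sufficient
and has degree $2\gamma$, contradicting (2.8.1). This proves assertion 3).

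\pa{2.9} Theorem (0.5) is now proved. For $t\ge5$ it shows that the subschemes of
length two not separated by $|K+tL|$ correspond bijectively to the points of the
finite set $X$. If $jL$ is spanned, then $|jL|$ defines a finite morphism. So, for
any curve $C$ and $x\in C$, some member of $|jL|$ contains $x$ but not $C$, and
$\mult_xC\le jLC$. By assertion 3), $X$ is then empty for $t\ge j+3\ge5$. This
proves Corollary (0.6).

\pa{2.10} {\it Remark.} To prove (0.1) for threefolds, it remains to exclude the
points of $X$. For a single tangent vector, (2.8) provides only one parameter in
$J'_x$. We then have no bound for the number of generators of $J'_x$, and hence
none for the multiplicity of the center at $x$. The argument above does not control
the degree of a sufficient divisor in that situation.

\end{document}
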